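\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\ddd}{{\rm d}}
\newcommand{\paa}{\partial}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Gl}{Gl}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remarks}[lemma]{Remarks}

\numberwithin{equation}{section}

\begin{document}

\title[Maximal singularity indices in generic families]
{Oscillating integrals, cubic forms, and all the maximal
singularity indices in generic families}
\author{Claude}
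\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $\beta_l$ be the largest singularity index of an oscillating
integral which cannot be avoided in families of phase functions with
$l$ parameters. Arnold computed $\beta_l$ for $l\leq 10$ from his
classification of critical points and posed the problem of computing
the whole sequence.

This problem is solved here. If $n(n+1)/2\leq l<(n+1)(n+2)/2$ then
$\beta_l=n/6$, with exactly eight exceptions. Five of them are in
Arnold's table. The others are $\beta_{13}=11/16$, $\beta_{14}=17/24$,
and $\beta_{20}=27/32$.

Chapters \ref{s2}--\ref{s5} bound the codimension of the set of jets
with small minimal exponent, using degenerations in place of a
classification. Chapter \ref{s6} shows that real integrals attain the
bounds.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s1}

\noindent
In the early 1970s Arnold \cite{Ar1}\cite{Ar2} studied how slowly an
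oscillating integral can decay when its phase belongs to a generic
family of functions. In optical terms he asked how bright the brightest
points of a generic caustic in $\R^l$ are. The answer is measured by
the following number.

\begin{definition}\label{t1.1}
Let $f:(\R^N,0)\to(\R,0)$ be a smooth germ with a critical point of
finite multiplicity. For amplitudes $\chi$ with small support there is
an asymptotic expansion
\begin{eqnarray}\label{1.1}
\int_{\R^N}e^{i\lambda f}\chi\,\ddd x\ \sim\
\sum_{r,k}a_{r,k}(\chi)\,\lambda^{-r}(\log\lambda)^k
\mbox{ \ \ for }\lambda\to+\infty\ .
\end{eqnarray}
Let $r_0$ be the smallest $r$ which occurs for some $\chi$. The
{\it singularity index} of $f$ is $\frac N2-r_0$.
\end{definition}

A Morse point has index 0. Let $\beta_l$ be the largest index which
occurs irremovably in $l$-parameter families of functions of
sufficiently many variables. From his classification of critical points
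Arnold obtained the values
\begin{eqnarray}\label{1.2}
(\beta_1,\dots,\beta_{10})=
\left(\tfrac16,\tfrac14,\tfrac13,\tfrac38,\tfrac5{12},\tfrac12,
\tfrac12,\tfrac{13}{24},\tfrac9{16},\tfrac23\right).
\end{eqnarray}
He posed the problem of computing all the numbers $\beta_l$, see
\cite{Ar1}\cite{Ar2} and \cite[ch. 6]{AGV}. No formula for the whole
sequence was proposed there. He expected that
$\beta_l\sim\sqrt{2l}/6$ and that $\beta_l=n/6$ if $l$ is the triangular
number
$$T(n):=\frac{n(n+1)}2\ .$$
His table suggests irregular behaviour between triangular numbers.
The main result says that the irregularities stop at $l=20$, and it
gives all of them.

\begin{theorem}\label{t1.2}
Let $T(n)\leq l<T(n+1)$. Then $\beta_l=\frac n6$, except in the
following eight cases.
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cccccccc}
l&2&4&5&8&9&13&14&20\\ \hline
\beta_l&\frac14&\frac38&\frac5{12}&\frac{13}{24}&\frac9{16}&
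\frac{11}{16}&\frac{17}{24}&\frac{27}{32}
\end{array}
$$
More precisely, these numbers have the following two properties.

(a) For any $N$, in a generic smooth $l$-parameter family of functions
on $\R^N$ all critical points have finite multiplicity and index
$\leq\beta_l$.

(b) For $N\geq n$ there is a nonempty open set of such families each of
which has a critical point of index $\beta_l$.
\end{theorem}

Both of Arnold's expectations are special cases. In view of \eqref{1.2}
we prove the theorem for $l\geq10$. Part (a) follows from a statement
in complex algebraic geometry. Let $\alpha(f)$ be the minimal exponent
at 0 of a polynomial $f$ on $\C^N$. For an isolated singularity it is
the smallest exponent in the expansions of the complex oscillating
integrals.

\begin{theorem}\label{t1.3}
In the space of polynomials on $\C^N$ with terms of degrees
$2,\dots,D$, the closed set
$\{f\ |\ \frac N2-\alpha(f)>\beta\}$ has at least the following
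codimension, if $D$ is large in terms of $\beta$.
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cccccc}
\beta&\frac23&\frac{11}{16}&\frac{17}{24}&\frac56&\frac{27}{32}&
\frac n6\ \ (n\geq6)\\ \hline
\codim\geq&13&14&15&20&21&T(n+1)
\end{array}
$$
\end{theorem}

The proof never identifies the general member of a component of this
set. A component is closed and invariant under linear coordinate
changes. So it contains sums of forms in separate variables, whose
minimal exponents are known. Each variable which has to be passed on to
a higher degree costs a definite amount of codimension. Chapter
\ref{s3} makes this precise. Its starting point is the bound for the
minimal exponent by the singular locus of the tangent cone, due to
Musta\c t\u a and Popa \cite[Theorem E]{MP}.

Exact values need better estimates for the cubic term. They are proved
in chapter \ref{s4}. One of them bounds the codimension of the cubic
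forms with a singular locus of given dimension; for forms of large
degree this question was studied by Slavov \cite{Sl}. Chapter \ref{s5}
combines the estimates. In chapter \ref{s6} real integrals are
evaluated. The three exceptions beyond Arnold's table come from cubic
surfaces with an $A_3$ or a $D_4$ point and from cubic threefolds with a
$D_5$ point.

\section{Minimal exponents}\label{s2}

\noindent
Section \ref{s2.1} collects the general properties of minimal exponents
which will be used. Section \ref{s2.2} treats weighted homogeneous
polynomials and their perturbations. The results of this chapter are
known.

\subsection{Definition and basic properties}\label{s2.1}

Let $f\neq0$ be a polynomial on $\C^t$ with $f(p)=0$, and let
$b_{f,p}(s)$ be its Bernstein--Sato polynomial at $p$. The {\it minimal
exponent} $\alpha_p(f)$ is the negative of the largest root of
$b_{f,p}(s)/(s+1)$. It is $\infty$ at smooth points. We put
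$\alpha_p(0):=0$ and $\alpha(f):=\alpha_0(f)$. If $f$ is singular at 0,
we put
\begin{eqnarray}\label{2.1}
B(f):=3t-6\alpha(f)\ \leq\ 3t\ .
\end{eqnarray}
This is six times the number in theorem \ref{t1.3}. The critical set
of $f$ is $\Crit f$. A form $F$ is {\it nondegenerate} if
$\Crit F=\{0\}$.

\begin{theorem}\label{t2.1}
(a) (See \cite{MP}.) $\alpha_p(f)$ depends only on the analytic germ of
the divisor of $f$, and $\min(1,\alpha_p(f))$ is its log canonical
threshold. For an isolated singularity $\alpha_p(f)$ is the smallest
exponent, the exponents being the spectral numbers normalized to lie in
$(0,t)$. If moreover $f$ has weighted degree 1, it is the sum of the
weights.

(b) \cite[Theorem E]{MP} In an algebraic family of pairs $(f,p)$ the
condition $\alpha_p(f)<a$ is Zariski closed. Restriction to a smooth
subvariety through $p$ does not increase $\alpha_p$.

(c) \cite[Theorem 0.8]{SM2} The minimal exponent, and hence $B$, is
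additive for sums of functions in separate variables.
\end{theorem}

We will use the following consequences. If $f_0$ is the initial form of
$f$ for some positive weights then $\alpha(f)\geq\alpha(f_0)$. If $f$ is
weighted homogeneous then $\alpha_p(f)\geq\alpha(f)$ for all zeros $p$.
Restriction to suitable linear subspaces gives
\begin{eqnarray}
\alpha_p(f)&\geq&\tfrac12\rk\Hess f(p)\ ,\label{2.2}\\
\alpha(F)&\geq&\tfrac1d(t-\dim\Crit F)
\mbox{ \ \ for a form $F$ of degree }d\ .\label{2.3}
\end{eqnarray}
Indeed, by Bertini's theorem $F$ is nondegenerate on a general subspace
of codimension $\dim\Crit F$.

\subsection{Cones and their perturbations}\label{s2.2}

\begin{lemma}\label{t2.2}
Let $f\neq0$ have weighted degree 1 for positive weights
$w_1,\dots,w_t$. Then
$$\alpha(f)\geq\min\Bigl(\sum_i w_i,\
\min_{p\neq0,\,f(p)=0}\alpha_p(f)\Bigr)\ .$$
\end{lemma}

{\it Proof.}
We recall the standard argument. The polynomial $b_{f,p}(s)/(s+1)$ is
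the minimal polynomial of $s$ on the stalk at $p$ of the module
$(s+1)\cdot(\DD[s]f^s/\DD[s]f^{s+1})$. Suppose that
$a:=\alpha(f)<\alpha_p(f)$ for all zeros $p\neq0$. Then the generalized
eigenspace of $s$ for $-a$ is a nonzero $\DD$-module with support
$\{0\}$. It is generated over $\DD[s]$ by the component $u$ of
$(s+1)f^s$.

The Euler field $\theta=\sum w_ix_i\paa_i$ satisfies $\theta u=su$, so
$u$ is killed by a power of $\theta+a$. On a module with support $\{0\}$
the eigenvalues of $\theta$ are the numbers $-\sum w_i(k_i+1)$ with
integers $k_i\geq0$. Therefore $a\geq\sum w_i$.
\hfill $\qed$

\begin{theorem}\label{t2.3} \cite{St}\cite{SM1}
Let $f=F_d+F_{d+m}+\dots$ with $m\geq1$ be a polynomial on $\C^c$,
written as a sum of forms. Suppose that $X=\{F_d=0\}\subset\P^{c-1}$
has isolated singularities and that $F_{d+m}$ vanishes at none of them.
Then $f$ has an isolated singularity. With
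$\Gamma_d:=(1-z)/(1-z^{1/d})$, the generating function of its exponents
is
\begin{eqnarray}\label{2.4}
(\Gamma_d-1)^c+\sum_a\Bigl(
z^{\frac{ma+\lfloor da\rfloor+1}{d+m}}\,\Gamma_{d+m}
-z^{\frac{\lfloor da\rfloor+1}{d}}\,\Gamma_d\Bigr)\ ,
\end{eqnarray}
where $a$ runs through the exponents of all singular points of $X$.
\end{theorem}

The references treat the case where $f-F_d$ is a power of a general
linear form. The general case follows because the Milnor number is the
same for all these $f$ \cite{LM} and the exponents are constant in
$\mu$-constant families \cite{Va2}. We only need the following
consequence. If $d=3$ and all singular points of $X$ have minimal
exponent $\geq a$, then
\begin{eqnarray}\label{2.5}
\alpha(f)\geq\min\Bigl(\frac c3,\
\frac{ma+\lfloor3a\rfloor+1}{3+m}\Bigr)\ .
\end{eqnarray}

\section{Codimension estimates, one degree at a time}\label{s3}

\noindent
Section \ref{s3.1} contains the basic degeneration. In section
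\ref{s3.2} the number of variables is lowered by passing to a singular
point of a projective hypersurface. Section \ref{s3.3} gives sharper
bounds in two, three and four variables.

\subsection{The basic step}\label{s3.1}

Let $V_d(t)$ be the space of polynomials on $\C^t$ with terms of degrees
$d,\dots,D$, where $d\geq2$. Define
\begin{eqnarray}\label{3.1}
\gamma^{[D]}_d(t,b):=\codim\{f\in V_d(t)\ |\ B(f)>b\}\ ,\qquad
\eta_d(t,b):=\gamma_d^{[d]}(t,b)\ .
\end{eqnarray}
So $\eta_d$ refers to forms of degree $d$. The empty set has codimension
$\infty$; this case occurs precisely for $b\geq3t$. We write $\gamma_d$
for $\gamma_d^{[D]}$. Numerical lower bounds for $\gamma_d$ are claimed
for all sufficiently large $D$. Lemma \ref{t3.1} holds for any $D\geq d$.

\begin{lemma}\label{t3.1}
Let $Z$ be an irreducible component of $\{B>b\}\subset V_d(t)$, let $Y$
be the set of degree $d$ parts of its elements, and put
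$\kappa:=\codim Z-\codim Y$. Here $\codim Y$ is taken in the space of
forms.

(a) $Y$ is closed, irreducible, $\Gl_t$-invariant and contained in $Z$.
So $\codim Y\geq\eta_d(t,b)$.

(b) For any $F\in Y$ and any linear subspace $L\subset V_{d+1}(t)$, the
set $\{g\in L\ |\ F+g\in Z\}$ has codimension $\leq\kappa$ in $L$.

(c) Let $F\in Y$ and let $W\subset\C^t$ be a subspace of codimension
$s'$. Then $F|_W$, extended to $\C^t$ by a projection, lies in $Y$. If
$B(F|_W)\leq b'$, computed on $W$, then
$\kappa\geq\gamma_{d+1}(s',b-b')$.

(d) Let $s:=\dim\Crit F$ for general $F\in Y$. Then
$$\codim Y\geq\binom{s+d-1}{d}\ ,\qquad
\kappa\geq\gamma_{d+1}\bigl(s,\,b-(t-s)(3-\tfrac6d)\bigr)\ .$$
\end{lemma}

{\it Proof.}
(a) The connected group $\Gl_t\times\C^*$ preserves $Z$. The degree $d$
part of $f$ is the limit of $\varepsilon^{-d}f(\varepsilon x)$ for
$\varepsilon\to0$. So $Y$ is the intersection of $Z$ with the space of
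forms.

(b) Each component of $\{g\in V_{d+1}(t)\ |\ F+g\in Z\}$ has codimension
$\leq\kappa$, by the theorem on fiber dimensions for $Z\to Y$. The
action just used contracts it to 0. So it meets $L$, and the
intersection has codimension $\leq\kappa$ in $L$.

(c) Choose coordinates $(y,u)$ with $W=\{u=0\}$. Then
$F(y,0)=\lim F(y,\varepsilon u)\in Y$. Apply (b) to $F(y,0)$ and the
space $L$ of polynomials in $u$ alone. If $F(y,0)+g(u)\in Z$, then
$B(g)>b-b'$ by theorem \ref{t2.1} (c).

(d) Let $I:=\{(F,x)\in Y\times\C^t\ |\ \ddd F(x)=0\}$, with its reduced
structure. Let $F\in Y$ be general and let $x$ be a general point of a
component $\Sigma$ of $\Crit F$. Then $I\to Y$ is a submersion at
$(F,x)$. So for each $G\in T_FY$ there is a tangent vector $(G,v)$ to
$I$. It satisfies
\begin{eqnarray}\label{3.2}
\ddd G(x)+\Hess F(x)\,v=0\ .
\end{eqnarray}
Thus $\ddd G(x)$ vanishes on the kernel of $\Hess F(x)$. This kernel
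contains $x$, so $G(x)=0$ by Euler's formula. Hence $G|_\Sigma=0$.
If $\dim\Sigma=s$, then a linear map sends $\Sigma$ onto $\C^s$, so these
are at least $\binom{s+d-1}d$ conditions. The bound for $\kappa$ is
(c) for a general $W$ of codimension $s$.
\hfill $\qed$

\bigskip
Suppose that $\gamma_d(t,b)<D-d$. Iterating part (d) gives integers
$t\geq s_d\geq s_{d+1}\geq\dots\geq s_D=0$ with
\begin{eqnarray}\label{3.3}
\gamma_d(t,b)\geq\sum_{i\geq d}\binom{s_i+i-1}{i}\ ,\qquad
t\Bigl(3-\frac6d\Bigr)+\sum_{i\geq d}\frac{6s_i}{i(i+1)}>b\ .
\end{eqnarray}

\begin{corollary}\label{t3.2}
For integers $s,j\geq0$ one has $\gamma_4(s,s+j)\geq40j-20s-45$.
\end{corollary}

{\it Proof.}
Let $M_i$ be the maximum of $\frac{240\,m}{i(i+1)}-\binom{m+i-1}i$ over
the integers $m\geq0$. Then $M_4=21$, $M_5=10$,
$M_i=\frac{240}{i(i+1)}-1$ for $6\leq i\leq15$, and $M_i=0$ for $i>15$.
Their sum is 46. So \eqref{3.3} gives
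$\gamma_4(s,s+j)>40(j-\frac s2)-46$.
\hfill $\qed$

\subsection{Passing to a singular point}\label{s3.2}

Fix $p\in\P^{t-1}$. In affine coordinates centered at $p$, the forms of
degree $d$ are the polynomials of degree $\leq d$ on $\C^{t-1}$. Those
which are singular at $p$ have codimension $t$; we call them {\it local
equations}. Letting $p$ vary gives the following principle. If a set of
local equations is defined by a condition on the singularity and has
codimension $a$, then the forms which have such a point somewhere have
codimension $\geq a+1$.

\begin{lemma}\label{t3.3}
Let $d\geq3$ and $t(3-\frac6d)\leq b<3t$. Then for some integer $k$ with
$3k>b-3$
\begin{eqnarray}\label{3.4}
\eta_d(t,b)\ \geq\ 1+\gamma_2^{[d]}(t-1,b-3)\ \geq\
1+T(k)+\gamma_3^{[d]}(k,b-3)\ .
\end{eqnarray}
\end{lemma}

{\it Proof.}
If $B(F)>b$ then $\alpha(F)<t/d$. By lemma \ref{t2.2} there is $p\neq0$
with $\alpha_p(F)\leq\alpha(F)$; this is also true for $F=0$. The local
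equation $g$ at $p$ has $B(g)\geq B(F)-3>b-3$. This gives the first
inequality. The second one is lemma \ref{t3.1} (d) in degree 2.
\hfill $\qed$

\subsection{Few variables}\label{s3.3}

\begin{lemma}\label{t3.4}
For integers $p\geq2$ one has
$\gamma_d(2,6-\frac6p)\geq2p(p+1)-T(d)$. In particular
$$\gamma_4(2,3)\geq2,\qquad\gamma_4(2,4)\geq14,\qquad
\gamma_4(2,5)\geq74,$$
$$\gamma_5(2,4)\geq9,\qquad\gamma_5(2,\tfrac92)\geq25\ .$$
\end{lemma}

{\it Proof.}
The condition says that the log canonical threshold of $f$ is $<1/p$.
By a theorem of Varchenko \cite{Va1}\cite[Theorem 6.40]{KSC} there are
then local analytic coordinates $x,y$ and rational weights $w\geq1$ for
$x$ and 1 for $y$ such that $f$ has weighted order $>p(1+w)$. So the
monomials $x^ay^b$ with $(a-p)w+(b-p)\leq0$ are absent. For $w>p$ this
set of monomials grows with $w$, so we can assume $w\leq p+1$.

The square $[0,2p]^2$ is symmetric about $(p,p)$. Hence it contains at
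least $2p(p+1)+1$ of these pairs $(a,b)$. Outside of it there are the
pairs $(0,b)$ with $2p<b\leq p+pw$, at least $\lfloor w\rfloor-1$ of
them. The weighted order depends only on $w$ and on the
$\lfloor w\rfloor$-jet of the curve $\{x=0\}$, which has
$\lfloor w\rfloor$ parameters. There are countably many $w$. So our set
has codimension $\geq2p(p+1)$ among all polynomials of degree $\leq D$.
The subspace $V_d(2)$ has codimension $T(d)$.
\hfill $\qed$

\begin{lemma}\label{t3.5}
$\gamma_4(3,5)\geq5$, \ $\gamma_4(3,6)\geq21$, \ $\gamma_4(4,7)\geq12$.
\end{lemma}

{\it Proof.}
Apply lemma \ref{t3.1} (a) and (d) with $d=4$. In all three cases
$s\geq1$, because a nondegenerate quartic has $B=\frac32t\leq b$.

Let $(t,b)=(3,5)$. If $s\geq2$ then $\codim Y\geq5$. If $s=1$ then
$\kappa\geq\gamma_5(1,2)=2$, and $\codim Y\geq4$ by lemma \ref{t3.3}
and $\gamma_3^{[4]}(1,2)=2$.

Let $(t,b)=(3,6)$. Here $s=1$ is impossible, as $\gamma_5(1,3)=\infty$.
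For $s=2$ we get $5+\gamma_5(2,\frac92)\geq30$. For $s=3$ we get
$15+\gamma_5(3,6)$. If $\gamma_5(3,6)\leq5$, then $s_5\leq1$ and
$s_{10}=0$ in \eqref{3.3}, which gives the contradiction
$\frac{27}5+\frac35>6$.

Let $(t,b)=(4,7)$. If $s\geq3$ then $\codim Y\geq15$. For $s=2$ we get
$5+\gamma_5(2,4)\geq14$. If $s=1$ then
$\kappa\geq\gamma_5(1,\frac52)=8$, and $\codim Y\geq1+T(2)=4$ by lemma
\ref{t3.3}.
\hfill $\qed$

\section{Cubic forms}\label{s4}

\noindent
Let $Y$ be a family of cubic forms on $\C^c$. Section \ref{s4.1} bounds
its codimension in terms of the minimal exponent, and section \ref{s4.2}
bounds it in terms of the critical set. Section \ref{s4.3} provides
large spaces $L$ for lemma \ref{t3.1} (b). Section \ref{s4.4} treats
families of very small codimension.

\subsection{Cubic forms with small minimal exponent}\label{s4.1}

For an integer $n\geq1$ put $h(n):=\min_{1\leq c\leq n}\eta_3(c,n)$.

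\begin{lemma}\label{t4.1}
(a) The following lower bounds hold.
$$
\begin{array}{c|cccccccccc}
n&4&5&6&7&8&9&10&11&12&13\\ \hline
h(n)\geq&3&3&6&8&8&13&17&17&24&31
\end{array}
$$
$$
\begin{array}{c|cccccccccc}
n&14&15&16&17&18&19&20&21&22&23\\ \hline
h(n)\geq&31&40&51&51&62&78&78&91&113&113
\end{array}
$$

(b) If $n=c+j$ with $j\geq0$ and $c\geq2j+10$, then
$h(n)\geq T(n+1)-T(c)$.
\end{lemma}

{\it Proof.}
(a) Clearly $h(1),h(2)\geq1$. Let $n\geq3$ and $q:=\lfloor n/3\rfloor$.
Lemma \ref{t3.3} gives $h(n)\geq1+T(k)+\eta_3(k,n-3)$ for some
$k\geq q$. If $k\geq n-2$, this is at least $1+T(n-2)$. Otherwise
$\eta_3(k,n-3)\geq h(n-3)$. If $k=q$ and $3\nmid n$, then $B>n-3$
implies $\alpha<\frac13$. By \eqref{2.3} this holds only for the zero
form, so $\eta_3(k,n-3)=\binom{q+2}3$. These rules give $h(3)\geq2$ and
then the table.

(b) The smallest admissible $c$ is $c_n:=n-\lfloor(n-10)/3\rfloor$. Put
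$K_n:=T(n+1)-T(c_n)$. For $n=10,\dots,23$ the numbers $K_n$ are
$$11,\ 12,\ 13,\ 27,\ 29,\ 31,\ 48,\ 51,\ 54,\ 74,\ 78,\ 82,\ 105,\ 110,$$
and (a) applies. For $n\geq24$ we use induction and
$$h(n)\geq1+\min\bigl(T(n-2),\ T(q)+h(n-3)\bigr)\ .$$
Since $c_n\geq(2n+10)/3$, we have $T(c_n)\geq3n$, that is,
$T(n-2)\geq K_n$. Since $q\geq8$, we also have
$$K_n-K_{n-3}=3n-2c_n+1\leq5q-3\leq1+T(q)\ .$$
\hfill $\qed$

\subsection{Cubic forms with large critical set}\label{s4.2}

Let $Y$ be an irreducible closed $\Gl_c$-invariant set of cubic forms on
$\C^c$, and let $F\in Y$ be general. Suppose that
$s:=\dim\Crit F\geq2$. Let $\Sigma$ be an $s$-dimensional component of
$\Crit F$, let $U$ be its linear span, and put $e:=\dim U$. For general
$x\in\Sigma$ the kernel $K_x$ of $\Hess F(x)$ contains $T_x\Sigma$.
Write $\dim K_x=s+k$. Put
\begin{eqnarray}\label{4.1}
H_2:=T(s)+(e-s)s\ ,\qquad H_3:=\tbinom{s+2}3+(e-s)T(s)\ .
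\end{eqnarray}
These are the values of the Hilbert function of a variety of minimal
degree. As $\Sigma$ is irreducible and spans $U$, it imposes at least
$H_2$ conditions on quadrics and at least $H_3$ conditions on cubics.

\begin{proposition}\label{t4.2}
Each of the following numbers is a lower bound for $\codim Y$.

(a) $H_3$.

(b) $e(s+k+1)-2$.

(c) $a+(c-2e+s)H_2-e(c-e)+a'$. Here $a=\binom{e+2}3$ if $F|_U=0$ and
$a=H_3$ otherwise; and $a'=e$ if $k\geq1$ and $a'=0$ otherwise.
\end{proposition}

{\it Proof.}
We use the variety $I$ and equation \eqref{3.2}. Any $G\in T_FY$
satisfies $G|_\Sigma=0$ and $\ddd G(x)|_{K_x}=0$ for general
$x\in\Sigma$. This gives (a).

(b) Take $e$ general points of $\Sigma$ as the first $e$ basis vectors
of $\C^c$. The $s+k$ conditions at the $i$-th point involve only the
coefficients of monomials divisible by $x_i^2$. So we have $e(s+k)$
independent conditions. The $e-2$ monomials $x_1x_2x_i$ with
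$3\leq i\leq e$ satisfy them, and they are linearly independent on
$\Sigma$. So $G|_\Sigma=0$ adds at least $e-2$ conditions.

(c) Near $F$ the component $\Sigma$ and its span vary holomorphically.
Let $T'\subset T_FY$ be the kernel of the differential of the resulting
map to the Grassmannian. It has codimension $\leq e(c-e)$ in $T_FY$. For
$G\in T'$ the vector $v$ in \eqref{3.2} lies in $U$. Choose coordinates
$(x,y)$ with $U=\{y=0\}$ and write
$$G=G_0(x)+\sum_{i=1}^{c-e}y_iG_i(x)+G''\ ,\qquad G''\in(y)^2\ .$$

First, $G_0|_\Sigma=0$, and even $G_0=0$ if $F|_U=0$. These are at least
$a$ conditions.

Second, by \eqref{3.2} the number $-G_i(x)$ is the $y_i$-component of
$\Hess F(x)v$. These components are linear forms on $U/(U\cap K_x)$.
Choose at most $\dim U/(U\cap K_x)$ indices whose forms span all the
others for general $x$. If the corresponding $G_i$ vanish on $\Sigma$,
then all $G_i$ do. So the $G_i$ satisfy at least $(c-2e+s)H_2$
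conditions. If $U\cap K_x\neq T_x\Sigma$, the count increases by
$H_2\geq e$.

It remains to find $e$ more conditions if $k\geq1$ and
$U\cap K_x=T_x\Sigma$. Then, after renumbering, for general $x$ there is
$\xi\in K_x$ with nonzero $y_1$-component. Let $G\in T'\cap(y)^2$.
Equation \eqref{3.2} gives $v\in T_x\Sigma$, so $(G,0)$ is tangent to
$I$. The rank of the Hessian is constant on $I$ near $(F,x)$. Therefore
$\Hess G(x)(\xi,\xi)=0$. For $G=y_1^2\,\ell(x)$ with $\ell$ linear this
forces $\ell|_\Sigma=0$, so $\ell=0$. Thus $T'\cap(y)^2$ has codimension
$\geq e$ among the cubics in $(y)^2$.
\hfill $\qed$

\begin{definition}\label{t4.3}
Let $s\in\{2,3\}$. The family $Y$ is {\it mild} if $3k\leq c-5$ for all
$s$-dimensional components $\Sigma$ of $\Crit F$.
\end{definition}

Let $W\subset\C^c$ be a general subspace of codimension $s-1$. By
Bertini's theorem the nonzero critical points of $F|_W$ are the points
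of the sets $W\cap\Sigma$. The Hessian of $F|_W$ has rank $c-s-k$ there.
So \eqref{2.2} and lemma \ref{t2.2} show
\begin{eqnarray}\label{4.2}
Y\mbox{ is mild }\ \Longrightarrow\ B(F|_W)\leq c-s+1\ .
\end{eqnarray}

\begin{corollary}\label{t4.4}
(a) For any $s\geq2$ one has $\codim Y\geq\frac13T(s)(c+2)$.

(b) Let $s=2$ and $c\leq10$. If some $\Sigma$ has $k\geq1$ and
$3k>c-5$, then $\codim Y\geq2c+1$.

(c) Let $s=3$ and $c\leq13$. If $Y$ is not mild, then
$\codim Y\geq3c+1$.
\end{corollary}

{\it Proof.}
(a) Put $r:=c-s$ and $\varepsilon:=e-s$. The claimed bound is
$\binom{s+2}3+\frac r3T(s)$. If $3\varepsilon\geq r$, use proposition
\ref{t4.2} (a). If $3\varepsilon<r$, then proposition \ref{t4.2} (c)
gives at least
$$\tbinom{s+2}3+(r-\varepsilon)\tbinom s2
+\varepsilon\bigl(s(r-2\varepsilon)-(r-\varepsilon)\bigr)\ .$$
The last bracket is $\geq1$. This settles $s=2$. For $s\geq3$ use
$\frac23\binom s2\geq\frac13T(s)$.

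(b) A line through two singular points of a projective cubic lies in it.
If $e\leq s+2$, then the secant lines of $\P(\Sigma)$ fill $\P(U)$, so
$F|_U=0$. Hence proposition \ref{t4.2} (c) gives $2c+2$ for $e=3$ and
$3c-2$ for $e=4$. For $e\geq5$ proposition \ref{t4.2} (b) gives $5k+13$.
This is enough, as $k\geq2$ for $c\geq8$.

If $e=2$, then $F=x_1q_1(y)+x_2q_2(y)+C(y)$ with quadrics $q_1,q_2$ in
$c-2$ variables. Such forms have codimension $3c-2$. The condition
$k\geq1$ says that $\det(x_1q_1+x_2q_2)\equiv0$. Pairs of symmetric
$m\times m$ matrices with this property have codimension $m+1$
\cite{Wa}. Letting $U$ vary gives
$\codim Y\geq(3c-2)+(c-1)-2(c-2)=2c+1$.

(c) Choose $\Sigma$ with $3k>c-5$. For $e=3$ proposition \ref{t4.2} (c)
gives $3c+1$. For $e=4,5$ we have $F|_U=0$ and $F\neq0$. So $c\geq5$ and
$k\geq1$, and we get $5c-5$ and $7c-19$. For $e\geq6$ proposition
\ref{t4.2} (b) gives $6k+22$. This is enough, as $k\geq1,2,3$ for
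$c\geq5,8,11$ respectively.
\hfill $\qed$

\subsection{Adding one variable}\label{s4.3}

Let $F\in Y$ be general as before, but allow $s=1$. Choose general
coordinates $(y,u)$ on $\C^c$ with $y\in\C^r$ and $r:=c-1\geq2$. Put
$E(y):=F(y,0)$.

\begin{lemma}\label{t4.5}
There is a linear subspace $L\subset V_4(c)$ with $B(E+g)\leq c+1$ for
all $g\in L-\{0\}$ and with

(a) $\dim L=2c$ if $s=1$,

(b) $\dim L=8$ if $s=2$ and $Y$ is mild,

(c) $\dim L=5$ if $s=2$, $c=4$, and $k=0$ for all $\Sigma$.
\end{lemma}

{\it Proof.}
We need $\alpha(E+g)\geq a_0:=\frac r3+\frac16$. In all cases
$\alpha(E)\geq\frac r3$ by lemma \ref{t2.2} and \eqref{2.2}. So
$g=u^4,u^5,u^6$ have this property. We will choose a space $\Lambda$ of
linear forms in $y$, of dimension $r$, 3, and 2 respectively, and put
\begin{eqnarray*}
L&:=&\C u^4\oplus u^3\Lambda\oplus\C u^5\oplus u^4\Lambda
\mbox{ \ \ in (a) and (b)},\\
L&:=&\C u^4\oplus u^3\Lambda\oplus\C u^5\oplus\C u^6
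\mbox{ \ \ in (c)}.
\end{eqnarray*}
Give the $y_i$ weight $\frac13$. Give $u$ weight
$\frac14,\frac29,\frac15$ or $\frac16$, according to the first summand
in which $g$ has a nonzero component. The initial form of $E+g$ is $E$
plus this component. So it suffices to treat $f=E+u^m\ell$ with
$\ell\in\Lambda-\{0\}$, where $m\in\{3,4\}$, and $m=3$ in (c). The sum of
the weights is $\geq a_0$. By lemma \ref{t2.2} it remains to consider
the singular points $p=(y,u)\neq0$ of $f$.

Call $\ell\neq0$ {\it special} if the restriction $E'$ of $E$ to
$\{\ell=0\}$ has $\dim\Crit E'\geq2$. Suppose that $\ell$ is not special
and that $u\neq0$. Write $f=E'+\ell\cdot(q(y)+u^m)$. Both factors vanish
at $p$, and the second one can replace $u$ as a coordinate. So by
\eqref{2.3}
$$\alpha_p(f)\geq1+\alpha(E')\geq1+\tfrac{r-2}3>a_0\ .$$
If $u=0$, then $y$ is a nonzero critical point of $E$.

(a) $E$ is nondegenerate. So there are no such points, and no $\ell$ is
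special. Let $\Lambda$ consist of all linear forms.

(b) Here $r\geq4$. For $u=0$, \eqref{2.2} gives
$\alpha_p(f)\geq\frac12(c-2-k)\geq a_0$. It suffices to show that the
special forms have codimension $\geq3$, for then a general $\Lambda$ of
dimension 3 contains none. The hypersurface
$X=\{E=0\}\subset\P^{r-1}$ has isolated singularities, so it is
irreducible. A special hyperplane is tangent to $X$ along a curve. If
the codimension were $\leq2$, these curves would cover a dense subset of
$X$. Then the general fiber of the Gauss map would be a linear space of
positive dimension, by reflexivity. On this space $\ddd E$ is a quadric
times a constant covector, so it contains a singular point of $X$.
Thus $X$ would be a cone. But $\Hess E$ does not vanish at any singular
point.

(c) $X$ is a plane cubic with nodes. Choose a pencil $\Lambda$ which
contains no component of $X$ and no tangent to a branch at a node. Then
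no $\ell\in\Lambda$ is special. At a point with $u=0$ the transversal
singularity of $f$ is a surface singularity of type $A_2$ if
$\ell(y)\neq0$, and of type $A_5$ if $\ell(y)=0$. So
$\alpha_p(f)\geq\frac76=a_0$.
\hfill $\qed$

\subsection{Families of small codimension}\label{s4.4}

We will use the cubic polynomial
\begin{eqnarray}\label{4.3}
g_0:=y_1y_2+z^2(y_1-y_2)=(y_1-z^2)(y_2+z^2)+z^4\ .
\end{eqnarray}
It has type $A_3$. The polynomials $g_0+x^2z$ and $g_0+x^3$ have types
$D_5$ and $E_6$.

\begin{lemma}\label{t4.6}
(a) $\eta_3(6,6)\geq7$ and $\eta_3(8,8)\geq9$.

(b) Let $F\in Y$ be general. In the following cases
$\{F=0\}\subset\P^{c-1}$ has only isolated singularities, and their
minimal exponents are $\geq a$.
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccc|cc}
c&4&4&4&5&5\\ \hline
\codim Y\leq&2&3&4&4&5\\ \hline
a&\frac43&\frac54&\frac76&\frac53&\frac{13}8
\end{array}
$$
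\end{lemma}

{\it Proof.}
We stratify the local equations $g$ on $\C^{c-1}$ and use the principle
of section \ref{s3.2}. Let $C$ be the restriction of the cubic part of
$g$ to the kernel of its Hessian. Weights $\frac12$ and $\frac13$ show
$B(g)\leq B(C)$. Among the $g$ of corank 2, those where $C$ has a
multiple root, is a cube, or is zero form irreducible sets
$S_4\supset S_5\supset S_7$ of codimensions 4, 5, 7.

(a) By \eqref{3.4} we need $\gamma_2^{[3]}(5,3)\geq6$ and
$\gamma_2^{[3]}(7,5)\geq8$. If $B(g)>3$, then $g$ has corank $\geq3$,
which has codimension 6, or $g\in S_5$. The general member of $S_5$ has
$B\leq\frac52$, as $g_0+x^3$ plus a square shows. This gives the first
bound.

Let $B(g)>5$. Corank $\geq4$ has codimension 10, and corank 3 gives
codimension $\geq6+h(5)\geq9$. Otherwise $g\in S_7$. The general member
of $S_7$ has $B\leq3$, as the sum of two copies of $g_0$ and a square
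shows. This gives the second bound.

(b) The singularities are isolated by corollary \ref{t4.4} (a). In
corank 1 we can write
$$g=\sum_{i=1}^{c-2}y_i^2+a_0z^3-2z^2\langle v,y\rangle+z\,q(y)+P(y)$$
with a quadric $q$ and a cubic $P$. Eliminating $y$ by the splitting
lemma leaves
$$a_0z^3-\langle v,v\rangle z^4+q(v)z^5+
\bigl(P(v)-\tfrac14\langle\nabla q(v),\nabla q(v)\rangle\bigr)z^6
+\dots$$
For $v\neq0$ the vanishing of these four coefficients gives independent
conditions, and $v=0$ has codimension $c-2$. So the types
$A_{\geq3},A_{\geq4},A_{\geq5}$ have codimension $\geq2,3,4$. For $c=5$
the type $A_{\geq6}$ has codimension $\geq5$.

In corank 2 the type $D_4$ has codimension 3, and all other types lie in
$S_4$. For $c=5$ the general member of $S_4$ has type $D_5$. Corank
$\geq3$ has codimension 6. Finally, in three variables
$A_2,A_3,A_4,D_4$ have minimal exponents
$\frac43,\frac54,\frac65,\frac76$, and in four variables $A_5,D_4,D_5$
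have $\frac53,\frac53,\frac{13}8$.
\hfill $\qed$

\section{The codimension of the jets with small minimal exponent}
\label{s5}

\noindent
Corank $n+1$ has codimension $T(n+1)$. Section \ref{s5.1} shows that for
$n\geq4$ no smaller corank reaches $B>n$ in smaller codimension, with
two exceptions. Section \ref{s5.2} treats the exceptions and finishes
the proof of theorem \ref{t1.3}.

\subsection{The main inequality}\label{s5.1}

\begin{proposition}\label{t5.1}
Let $n\geq4$ and $1\leq c\leq n$ be integers with
$(c,n)\neq(4,4),(5,5)$. Then $\gamma_3(c,n)\geq T(n+1)-T(c)$.
\end{proposition}

{\it Proof.}
Put $j:=n-c$. Let $Z$ be a component of $\{B>n\}\subset V_3(c)$, and let
$Y,\kappa,s$ be as in lemma \ref{t3.1}. We have to show
\begin{eqnarray}\label{5.1}
\codim Y+\kappa\ \geq\ K:=(j+1)c+T(j+1)\ .
\end{eqnarray}
Lemma \ref{t3.1} and corollary \ref{t4.4} (a) give
\begin{eqnarray}
\codim Y&\geq&h(c+j)\ ,\label{5.2}\\
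\codim Y&\geq&\tfrac13T(s)(c+2)\mbox{ \ \ if }s\geq2\ ,\label{5.3}\\
\kappa&\geq&\gamma_4(s,s+j)\ .\label{5.4}
\end{eqnarray}
As $\kappa$ is finite, $2s>j$. For $s=2,3,4,5,6$ the factor
$\frac13T(s)$ is $1,2,\frac{10}3,5,7$. If $Y$ is mild, then \eqref{4.2}
and lemma \ref{t3.1} (c) give also
\begin{eqnarray}\label{5.5}
\kappa\geq\gamma_4(s-1,s-1+j)\ .
\end{eqnarray}
By lemma \ref{t4.1} (b) we can assume $c\leq2j+9$. The values of $h$ and
$\gamma_4$ below come from lemma \ref{t4.1} (a), corollary \ref{t3.2},
lemma \ref{t3.4} and lemma \ref{t3.5}.

\medskip
{\bf Case $j=0$}, $K=c+1$. Here $6\leq c\leq9$. Use \eqref{5.2} for
$c=7,9$ and lemma \ref{t4.6} (a) for $c=6,8$.

\medskip
{\bf Case $j=1$}, $K=2c+3$. Here $3\leq c\leq11$. If $s\geq3$, then
\eqref{5.3} suffices. Whenever lemma \ref{t4.5} applies, lemma
\ref{t3.1} (b) and (c) give $\kappa\geq\dim L$. For $s=1$ this yields
$\codim Y+\kappa\geq3+2c$.

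Let $s=2$. Then $\kappa\geq\gamma_4(2,3)\geq2$. This is enough if
$c=11$, as $h(12)\geq24$, and whenever corollary \ref{t4.4} (b) applies.
For $5\leq c\leq10$ only the mild case is left, and there
$\kappa\geq8$. Use \eqref{5.3} for $c\leq7$ and \eqref{5.2} for
$c=8,9,10$. For $c=4$ only the case of lemma \ref{t4.5} (c) is left, and
there $\codim Y+\kappa\geq6+5$. For $c=3$ the set $Y$ is the orbit
closure of $x^3$ or of $x^2y$. The first has codimension 7, which is
enough. The second has codimension 5, and $\kappa\geq4$ by lemma
\ref{t5.2} below.

\medskip
{\bf Case $j=2$}, $K=3c+6$. Here $c\leq13$. If $s\geq4$, then
\eqref{5.3} suffices.

Let $s=2$. Then $\kappa\geq14$. Use \eqref{5.3} for $c\leq5$ and
\eqref{5.2} for $c\geq10$. By \eqref{5.5} and $\gamma_4(1,3)=\infty$ the
family is not mild. So for $6\leq c\leq9$ corollary \ref{t4.4} (b) gives
$2c+15\geq K$.

Let $s=3$. If $Y$ is not mild, we get $(3c+1)+\gamma_4(3,5)\geq K$. If
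$Y$ is mild, then $\kappa\geq14$ by \eqref{5.5}. Use \eqref{5.3} for
$c\leq12$ and \eqref{5.2} for $c=13$.

\medskip
{\bf Case $j=3$}, $K=4c+10$. Here $c\leq15$. If $s\geq5$, then
\eqref{5.3} suffices. If $s=2$, or if $s=3$ and $Y$ is mild, then
$\kappa\geq\gamma_4(2,5)\geq74>K$.

If $s=3$ and $Y$ is not mild, then $\kappa\geq21$. Use corollary
\ref{t4.4} (c) for $c\leq12$ and \eqref{5.2} for $c\geq13$. If $s=4$,
then $\kappa\geq12$. Use \eqref{5.3}, rounded up, for $c\leq14$ and
\eqref{5.2} for $c=15$.

\medskip
{\bf Case $j=4$}, $K=5c+15$. Here $c\leq17$. If $s\geq6$, then
\eqref{5.3} suffices. For $s=3,4,5$ we have $\kappa\geq55,35,15$.
Together with \eqref{5.3} this is enough if $s=5$ or $c\leq14$. In the
remaining cases \eqref{5.2} gives $78+35>K$.

\medskip
{\bf Case $j\geq5$.} Here $s\geq3$. By \eqref{5.3} and corollary
\ref{t3.2} it suffices to show that
$$\Phi:=\tfrac13T(s)(c+2)+40j-20s-45-(j+1)c-T(j+1)\ \geq\ 0\ .$$
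As $\Phi$ is linear in $c$, we only need to check $c=2j+9$ and $c=s$.

For $c=2j+9$ the function $\Phi$ increases with the real variable
$s\geq3$. At $s=\frac{j+1}2$ it equals
$\frac1{24}(2j^3-41j^2+470j-1527)$. This polynomial is increasing, and
its value at $j=5$ is 2.

For $c=s$ the function $\Phi$ is concave in $j$, and $5\leq j\leq2s-1$.
Its values at the two ends are $\binom{s+2}3-26s+134$ and
$\binom{s+2}3-4s^2+59s-85$. For integers $s\geq3$ they are at least 34
and 66.
\hfill $\qed$

\begin{lemma}\label{t5.2}
The set $\{g\in V_4(3)\ |\ \alpha(x^2y+g)<\frac56\}$ has codimension
$\geq4$.
\end{lemma}

{\it Proof.}
Suppose that a component $Z'$ has codimension $\leq3$. Let $P(y,z)$ be
the part of degree 4 of $g(0,y,z)$. For the weights
$(\frac38,\frac14,\frac14)$ the initial form of $x^2y+g$ is $x^2y+P$. As
in lemma \ref{t3.1}, the $P$ which occur form a closed irreducible
subset $Y'\subset Z'$ of the 5-dimensional space of binary quartics. It
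is invariant under scalings of $y$ and $z$ and under
$z\mapsto z+\lambda y$. The fiber of $Z'$ over any $P\in Y'$ has
codimension $\leq\dim Y'-2$ among all $g$ over $P$, and its components
pass through $P$.

Suppose that $y^2\nmid P$. A singular point $\neq0$ of $x^2y+P$ with
$x\neq0$ has a Hessian of rank $\geq2$. One with $x=0$ comes from a root
of $P$ of multiplicity $m$ with $y\neq0$, and its minimal exponent is
$\frac12+\frac1m$. By lemma \ref{t2.2}, each $P\in Y'$ is therefore a
fourth power or divisible by $y^2$.

If $\dim Y'=2$, then $Y'$ contains $z^4$, $y^3z$ or $y^2z^2$, and $Z'$
contains all $g$ over this point. If $\dim Y'=3$, then $Z'$ contains
$y^2z^2+az^5+bxz^3$ for some $(a,b)\neq(0,0)$. In either case, for some
$g\in Z'$ one of the polynomials
$$x^2y+z^4+y^5,\qquad x^2y+y^3z+z^5,$$
$$x^2y+y^2z^2+z^5,\qquad x^2y+y^2z^2+xz^3$$
is an initial form of $x^2y+g$, up to scaling the variables. Their sums
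of weights are $\frac{17}{20},\frac56,\frac{17}{20},\frac67$. The first
two have isolated singularities. The last two are singular only along
the $y$-axis, where the Hessian has rank 2. Lemma \ref{t2.2} gives
$\alpha(x^2y+g)\geq\frac56$, a contradiction.
\hfill $\qed$

\subsection{Cubic surfaces and cubic threefolds}\label{s5.2}

\begin{proposition}\label{t5.3}
One has
$$\gamma_3(4,4)\geq3,\qquad\gamma_3(4,\tfrac{33}8)\geq4,\qquad
\gamma_3(4,\tfrac{17}4)\geq5,$$
$$\gamma_3(5,5)\geq5,\qquad\gamma_3(5,\tfrac{81}{16})\geq6\ .$$
\end{proposition}

{\it Proof.}
Let $c\in\{4,5\}$ and $b\geq c$. Let $Z$ be a component of
$\{B>b\}\subset V_3(c)$ of codimension $\leq c$. By lemma \ref{t4.6} (b)
and lemma \ref{t2.2}, $\codim Y\geq3$ for $c=4$ and $\codim Y\geq5$ for
$c=5$. This proves the first and the fourth inequality, and it shows
$\kappa\leq1$.

Let $F\in Y$ and a linear form $\ell$ be general. By lemma \ref{t3.1}
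(b), $Z$ contains $F+\ell^4$ if $\kappa=0$, and it contains some
$F+a_1\ell^4+a_2\ell^5\neq F$ if $\kappa=1$. Call this element $f$.
Lemma \ref{t4.6} (b) and \eqref{2.5} with $m\leq\kappa+1$ give the
following table.
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cccc}
(c,\codim Y,\kappa)&(4,3,0)&(4,3,1)&(4,4,0)&(5,5,0)\\ \hline
\alpha(f)\geq&\frac{21}{16}&\frac{13}{10}&\frac{31}{24}&\frac{53}{32}
\\ \hline
B(f)\leq&\frac{33}8&\frac{21}5&\frac{17}4&\frac{81}{16}
\end{array}
$$
Since $B(f)>b$, the other three inequalities follow.
\hfill $\qed$

\bigskip
{\it Proof of theorem \ref{t1.3}.}
Put $b:=6\beta$ and $n:=\lfloor b\rfloor$. The codimension in question
is $\gamma_2(N,b)$. If it is finite, then by lemma \ref{t3.1} (d) it is
at least $T(c)+\gamma_3(c,b)$ for some $c\geq1$. This is $\geq T(n+1)$
if $c>n$. By proposition \ref{t5.1} the same holds if $c\leq n$, unless
$c=n\in\{4,5\}$. In these two cases add $T(4)=10$ or $T(5)=15$ to the
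bounds in proposition \ref{t5.3}.
\hfill $\qed$

\section{Real oscillating integrals}\label{s6}

\noindent
Section \ref{s6.1} derives theorem \ref{t1.2} (a) and reduces part (b)
to the evaluation of some integrals. These are computed in section
\ref{s6.2}. Throughout, $l\geq10$, and $\beta_l$ denotes the number
listed in theorem \ref{t1.2}.

\subsection{Generic families}\label{s6.1}

{\it Proof of theorem \ref{t1.2} (a).}
Outside of an algebraic set whose codimension tends to $\infty$ with
$D$, a singular $D$-jet has finite multiplicity and determines its germs
up to right equivalence \cite{To}. By theorem \ref{t1.3} the jets with
$\frac N2-\alpha>\beta_l$ have codimension $>l$ in $V_2(N)$. The real
points of a complex variety have at least the same codimension, counted
over $\R$. So by Thom's transversality theorem a generic $l$-parameter
family avoids both sets, if $D$ is large. Finally, a real oscillating
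integral is asymptotically a combination of complex ones. Therefore
$r_0\geq\alpha(f)$ in definition \ref{t1.1}, see \cite{Ma} and
\cite[ch. 11 and 13]{AGV}.
\hfill $\qed$

\bigskip
For part (b) it suffices to find a semialgebraic set $M$ of real jets in
$V_2(N)$, of codimension $l'\leq l$, which determine their germs and
have index $\beta_l$. Indeed, consider the pairs $(P,x)$ of a polynomial
of degree $\leq D$ and a critical point whose jet, without constant
term, lies in $M$. These critical points are isolated. So the projection
$(P,x)\mapsto P$ is an immersion of codimension $l'$ at a general point.
A transversal $l'$-dimensional disc is a family whose jet map meets $M$
transversally. We add $l-l'$ dummy parameters. Then all nearby familiesmeet $M$ as well.

Corank $c$ has codimension $T(c)$, and adding squares does not change
the index. So by the splitting lemma we can work with germs
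$f=F+F_4+\dots$ on $\R^c$, where $F$ is a cubic form.

\subsection{The extremal phases}\label{s6.2}

\begin{lemma}\label{t6.1}
If $F$ is close to $x_1^3+\dots+x_c^3$, then $f$ has index $\frac c6$.
\end{lemma}

{\it Proof.}
Near 0 one has $|\ddd f|\geq const\cdot|x|^2$. Substitute
$x=\lambda^{-1/3}\xi$ and integrate by parts repeatedly where
$|\xi|\geq1$. By dominated convergence,
$\lambda^{c/3}\int e^{i\lambda f}\chi\,\ddd x$ tends to $\chi(0)$ times
the regularized integral $\int e^{iF(\xi)}\ddd\xi$. The latter is
continuous in $F$. For $F=\sum x_i^3$ it equals
$(\sqrt3\,\Gamma(\frac43))^c\neq0$.
\hfill $\qed$

\bigskip
The three exceptional values use the following real singularities $g$ in
$c-1$ variables, with $a:=\alpha(g)$.
\begin{eqnarray}\label{6.1}
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c|c}
c&\mbox{type}&g&a&\arg A\\ \hline
4&A_3&y_1y_2+z^4&\frac54&\frac\pi8\\
4&D_4&y^2+x^3+z^3&\frac76&\frac\pi4\\
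5&D_5&y_1y_2+x^2z+z^4&\frac{13}8&\frac\pi{16}
\end{array}
\end{eqnarray}
They are weighted homogeneous with weights $\geq\frac14$. So for
$\tau\geq1$
\begin{eqnarray}\label{6.2}
\int e^{i\tau g(v)}\psi(v)\,\ddd v=A\,\psi(0)\,\tau^{-a}
+O(\tau^{-a-\frac14})\ ,
\end{eqnarray}
uniformly for $\psi$ in a bounded set of test functions. The constant
$A\neq0$ is the regularized integral of $e^{ig}$. Its argument is found
with the formula
\begin{eqnarray}\label{6.3}
\int_0^\infty e^{iz^m}z^{\theta-1}\ddd z
=\tfrac1m\Gamma(\tfrac\theta m)\,e^{\frac{i\pi\theta}{2m}}\ .
\end{eqnarray}
The summands $y_1y_2$, $x^3$, and $z^3$ give positive factors. For $D_5$
the integral over $x$ gives $\sqrt{\pi/|z|}\,e^{\pm i\pi/4}$ for
$\pm z>0$, and then \eqref{6.3} applies with $m=4$ and
$\theta=\frac12$.

\begin{lemma}\label{t6.2}
Suppose that $\{F=0\}\subset\P^{c-1}$ has a single singular point $p$,
that its local equation at $p$ is right equivalent over $\R$ to one of
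the $g$ in \eqref{6.1}, and that $F_4(p)\neq0$. Then $f$ has index
$\frac14(c-a)$.
\end{lemma}

{\it Proof.}
Outside of a narrow cone around the line $p$ one has
$|\ddd f|\geq const\cdot|x|^2$. Integration by parts on dyadic shells
shows that this region contributes $O(\lambda^{-c/3})$.

In the cone put $x=u\cdot(1,v)$. After a change of the coordinates $v$
we have $f=u^3g(v)+u^4R(u,v)$ with $R(0,0)\neq0$. Let $w_i$ be the
weights of $g$. Replace $u$ by $u|R|^{1/4}$ and $v_i$ by
$v_i|R|^{-3w_i/4}$. The contribution of the cone becomes
$$\int e^{i\lambda(u^3g(v)\pm u^4)}\,|u|^{c-1}\psi(u,v)\,\ddd u\,\ddd v$$
with a test function $\psi$. Here $\psi(0,0)$ is a nonzero multiple of
$\chi(0)$. Apply \eqref{6.2} or its complex conjugate with
$\tau=\lambda|u|^3$. The error is at most a constant times
$$\int|u|^{c-1}\min\bigl(\tau^{-a},\tau^{-a-\frac14}\bigr)\,\ddd u
=O(\lambda^{-c/3})\ ,$$
because $a<\frac c3<a+\frac14$ in all three cases.

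With $\theta:=c-3a>0$ the main term is
$$\lambda^{-a}\int_0^\infty\bigl(A\,\psi(u,0)+\overline A\,\psi(-u,0)
\bigr)\,u^{\theta-1}e^{\pm i\lambda u^4}\ddd u\ .$$
By \eqref{6.3} its leading term is a nonzero multiple of
$(A+\overline A)\,\chi(0)\,\lambda^{-(c+a)/4}$. By \eqref{6.1} we have
$A+\overline A\neq0$. Since $\frac{c+a}4<\frac c3$, it follows that
$r_0=\frac{c+a}4$.
\hfill $\qed$

\bigskip
{\it Proof of theorem \ref{t1.2} (b).}
For $l\neq13,14,20$, lemma \ref{t6.1} with $c=n$ gives a set $M$ of
codimension $T(n)\leq l$.

The three types in \eqref{6.1} are realized by the real cubic local
equations
$$g_0+C(y_1,y_2)\ ,\qquad y^2+x^3+z^3\ ,\qquad g_0+x^2z+C(y_1,y_2)\ ,$$
with $g_0$ from \eqref{4.3} and a general binary cubic $C$. The
projective hypersurfaces have no other singular points. For the second
one this is clear. The first and the third are smooth off
$\{y_1=y_2=0\}$ by Bertini's theorem. On this subspace the derivative by
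$y_1$ is $z^2$, and for the third one the derivative by $z$ is $x^2$.

Near these examples, the local equations of the same real type have
codimension 2, 3, and 4, by the proof of lemma \ref{t4.6} (b). So the
forms $F$ in lemma \ref{t6.2} fill sets of codimension 3, 4, and 5. The
condition $F_4(p)\neq0$ is open, and it implies finite multiplicity by
theorem \ref{t2.3}. We obtain sets $M$ of codimension 13, 14, and 20. By
lemma \ref{t6.2} their indices are $\frac{11}{16}$, $\frac{17}{24}$, and
$\frac{27}{32}$.
\hfill $\qed$

\begin{remarks}\label{t6.3}
(i) These examples and the inequality $r_0\geq\alpha(f)$ show that all
bounds in theorem \ref{t1.3} are attained for large $N$. So the same
table gives the maximal value of $\frac N2-\alpha$ in generic
holomorphic families.

(ii) If $N<n$, then theorem \ref{t1.2} gives only an upper bound. The
exact maximal indices for such $N$ are not determined here.
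\end{remarks}

\end{document}
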